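\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

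\begin{document}
\title{Finite time blow-up for the forced 3D rotating Navier--Stokes equations with small data in critical Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Coriolis force can destroy the regularity of small solutions. For every $p>6$ and every nonzero speed of rotation, we construct a smooth initial velocity, arbitrarily small in $\dot B^{-1+3/p}_{p,1}$ and in $BMO^{-1}$, and a smooth force, arbitrarily small in $L^1_tL^3_x$, for which the rotating flow blows up in finite time while the non-rotating flow is global. The main step concerns the unforced equations: inertial waves issued from small data can cancel the rotation near a point and create there any prescribed axisymmetric strain. We use this strain to trigger the recently discovered forced Navier--Stokes singularity.
\end{abstract}

\section{Introduction}

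A viscous incompressible fluid filling $\R^3$, seen in a frame that rotates about the vertical axis, is governed by
\begin{equation}\label{NSC}
\left\{\begin{array}{l}
\pa_tu-\nu\Delta u+\Omega e_3\times u+u\cdot\na u+\na P=f,\\
\dv u=0,\\
u|_{t=0}=u_0.
\end{array}\right.
\end{equation}
Here $\nu>0$ is the viscosity, $\Omega$ is the Coriolis parameter and $f$ is an external force; see \cite{CDGG} for the physical background. If $u_0\in H^\infty=\bigcap_kH^k$ is divergence free and $f\in C_c^\infty$, there is a unique maximal solution $u\in C([0,T^*);H^\infty)$. We call it the strong solution.

When $\Omega=0$, the solution is global as soon as $u_0$ is small in one of the scaling invariant spaces
\[
\dot H^{\frac12}\subset L^3\subset \dot B^{-1+\frac3p}_{p,\infty}\subset BMO^{-1},\qquad 3<p<\infty .
\]
These results are due to Fujita and Kato \cite{FK}, Kato \cite{Kato}, Cannone \cite{Can} and Planchon \cite{Pla}, and Koch and Tataru \cite{KT}. A small force may be added; see for instance \cite{CP}.

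The Coriolis force does no work, and it is usually regarded as stabilizing. Indeed, a given finite energy smooth datum generates a global solution when $|\Omega|$ is large \cite{BMN,CDGG,KLT}. Small data theorems valid for all $\Omega$ are known in $H^{1/2}$ \cite{HS} and in spaces defined through the modulus of the Fourier transform \cite{GIMS,KY,IT}. Chen, Miao and Zhang \cite{CMZ} asked for an analogue of Cannone's theorem. They proved one in a hybrid space, which measures high frequencies in $\dot B^{-1+3/p}_{p,\infty}$ with $2\le p\le4$ and low frequencies in $\dot B^{1/2}_{2,\infty}$. Guo, Song and Yang \cite{GSY} recently reached $p<5$, again with a stronger norm at low frequencies, and they record the problem in the optimal Besov spaces as open.

The obstacle is that the Stokes--Coriolis semigroup is not uniformly bounded on $L^p$ for $p\ne2$. It was not known whether this only defeats the method or really endangers regularity. The ill-posedness result of \cite{IT} does not decide the matter, since it rests on the mechanism of \cite{BP}, which is present without rotation.

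We prove that the danger is real. We shall use the following theorem of OpenAI \cite[Theorem 1.1]{OAI}. A simplified proof was given by Lei and Ren \cite[Corollary 1.3]{LR}.

\begin{Theorem}[\cite{OAI,LR}]\label{thm:OAI}
There exist a compact set $K\subset\R^3$, a force $F_*\in C_c^\infty((0,\infty)\times\R^3)$ and smooth functions $U_*,P_*$ on $[0,1)\times\R^3$, supported in $K$ at each time, such that
\[
\pa_tU_*-\Delta U_*+U_*\cdot\na U_*+\na P_*=F_*,\qquad \dv U_*=0,\qquad \limsup_{t\uparrow1}\|U_*(t)\|_{L^\infty}=\infty .
\]
\end{Theorem}

Without rotation, the small data theory keeps such a singularity out of reach of small data and forces. The following observation suggests why rotation may bring it within reach. Take $\nu=\Omega=1$. Inertial waves of wavelength $L\gg1$ survive viscosity for a time $L^2$, and their $L^p$ norm disperses like $|t|^{-\frac32(1-\frac2p)}$. A packet that focuses at time $L^2$, with vorticity of order one, therefore starts with a critical norm of size
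\[
L^2\cdot (L^2)^{-\frac32(1-\frac2p)}=L^{\frac6p-1}.
\]
So for $p>6$, small data give access to inviscid rotating flows of any amplitude, provided that these flows disperse as $t\to-\infty$. The difficulty is to construct such flows far from the linear regime, and to make them do something useful.

Our main result is the following.

\begin{Theorem}\label{thm:main}
Let $\nu>0$, $\Omega\ne0$, $p>6$, $k\in\N$ and $\varepsilon>0$. There exist a divergence free $u_0\in C_c^\infty(\R^3)$ and $f\in C_c^\infty((0,\infty)\times\R^3)$ with
\[
\|u_0\|_{\dot B^{-1+\frac3p}_{p,1}}+\|f\|_{L^1(\R^+;W^{k,3})}+\|f\|_{L^\infty(\R^+;W^{k,3})}\le\varepsilon
\]
and the following properties.

{\rm(i)} The strong solution of \eqref{NSC} has $T^*<\infty$ and $\limsup_{t\uparrow T^*}\|u(t)\|_{L^\infty}=\infty$.

{\rm(ii)} The strong solution with the same $\nu,u_0,f$ and with $\Omega=0$ is global.
\end{Theorem}

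\begin{Remark}
The datum is also small in $\dot B^{-1+3/p}_{p,q}$ for every $q$, and in $BMO^{-1}$. Hence the theorems of Cannone--Planchon (for $p>6$) and of Koch--Tataru, in the form that allows a force small in the critical space $L^1_tL^3_x$, are false for rotating fluids. This is so even if the smallness constant may depend on $\Omega$. In that setting, some extra hypothesis such as the low frequency conditions of \cite{CMZ,GSY} is unavoidable.
\end{Remark}

\begin{Remark}
We do not obtain blow-up with $f=0$; to our knowledge this is open even for large data. We also do not claim that the exponent $6$ is optimal.
\end{Remark}

The core of the proof is the next theorem. It involves no force and does not depend on Theorem \ref{thm:OAI}. Set $\Sigma=\diag(-\frac12,-\frac12,1)$.

\begin{Theorem}\label{thm:strain}
Let $\nu=\Omega=1$, $f=0$, $p>6$, $k\in\N$, $T>0$ and $\gamma\in C^\infty([0,T])$. There exist times $t_n>0$, lengths $L_n\to\infty$ and axisymmetric strong solutions $u_n$ of \eqref{NSC} on $[0,t_n+L_n^2T]$, with data in $C_c^\infty$ tending to $0$ in $\dot B^{-1+3/p}_{p,1}$, such that the rescaled absolute velocities
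\[
\bar u_n(t,x)=L_n\Big(u_n(t_n+L_n^2t,L_nx)+\frac12e_3\times L_nx\Big)
\]
converge to $\gamma(t)\Sigma x$ in $C^1([0,T];C^k(B))$ for every ball $B$.
\end{Theorem}

\begin{Remark}
In particular $\curl u_n(t_n,0)\to-e_3$. The waves cancel the ambient rotation, and the fluid near the origin is then strained according to an arbitrary program.
\end{Remark}

To prove Theorem \ref{thm:strain} we superpose many weak wave packets on widely separated scales. Each packet sees the larger ones as a linear flow, and it slightly modifies the whole history of that flow. This yields a control system on a space of functions of time, which turns out to be approximately controllable for slow histories. We use it twice: first to prescribe the strain, and then, on a much slower time scale, to remove the absolute vorticity. For Theorem \ref{thm:main}, a rapid axial stretching amplifies a tiny impulse into the state of $U_*$ shortly before its singular time.

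Several ingredients have precedents. Accumulating strain from many scales goes back to \cite{BC,BL,EJ}, and hierarchies in which each layer sees a linear flow are central in \cite{CM}. Waves on linear flows are classical \cite{CC}, as is the response of columnar vortices to axial strain \cite{Lun}. The null structure behind Lemma \ref{lem:disp} is that of \cite{GPW}; see also \cite{RT}. Gaining control from an auxiliary large flow is in the spirit of Coron's return method \cite{Cor}. The cut-off of a vector potential, by which we finally insert $U_*$, is taken from Cao, Chi and Nie \cite{CCN}.

Section 2 fixes the spaces and gives a stability lemma. Section 3 treats waves on a linear flow. In Section 4 we superpose them into exact inviscid solutions, and in Section 5 we solve the control problem. Theorems \ref{thm:main} and \ref{thm:strain} are proved in Section 6.

\section{The function spaces and a stability lemma}

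We write $x=(x_h,x_3)$, $\jt=1+|t|$, $\jx=1+|x|$ and $Jv=e_3\times v$, and $\PP$ is the Leray projector. The Besov norm is $\|f\|_{\dot B^s_{p,q}}=\|2^{js}\|\Delta_jf\|_{L^p}\|_{\ell^q}$; see \cite{BCD} for its standard properties. Until Section 6 the Coriolis parameter is $1$ and time runs over $(-\infty,0]$. For $\nu\ge0$ and divergence free $u$, put
\[
\cN_\nu(u)=\pa_tu-\nu\Delta u+\PP(Ju+u\cdot\na u).
\]
The group $\cW(t)=e^{-t\PP J}$ is unitary on divergence free fields in $H^k$. It multiplies the two helical components by $e^{\pm it\xi_3/|\xi|}$.

\begin{Def}
A vector field is \emph{symmetric} if $v(Qx)=Qv(x)$ for every rotation $Q$ about the $x_3$ axis and for the reflection $x_3\mapsto-x_3$. Let $\cO=\{\xi:\xi_h\ne0,\ \xi_3\ne0\}$. We denote by $\cD$ the space of real, symmetric, divergence free fields $\phi$ with $\hat\phi\in C_c^\infty(\cO)$.
\end{Def}

The equation $\cN_\nu(u)=0$ is invariant under these symmetries, and a symmetric field vanishes at the origin.

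\begin{Def}
$\cX$ is the Banach space of $y\in C^2((-\infty,0])$ such that $\jt^{5/4}(|y|+|\dot y|+|\ddot y|)\to0$ as $t\to-\infty$. The norm is the supremum of this quantity.
\end{Def}

\begin{Lemma}\label{lem:stab}
Let $\nu\ge0$, $\theta>1$, $k\ge4$ and $-\infty\le t_0<0$. Let $U$ be divergence free and $C^1$ in time with values in $H^\infty$, and assume that
\[
\int_{t_0}^0\|\na U\|_{W^{k,\infty}}dt\le M,\qquad \|\cN_\nu(U)(t)\|_{H^k}\le\eta\jt^{-1-\theta}.
\]
If $t_0$ is finite, let $w_0\in H^\infty$ be divergence free with $\|w_0\|_{H^k}\le\eta\langle t_0\rangle^{-\theta}$. If $\eta\le\eta_0(k,\theta,M)$, there is a solution $U+w$ of $\cN_\nu=0$ up to time $0$, with $w(t_0)=w_0$ when $t_0$ is finite, such that
\[
\|w(t)\|_{H^k}\le C(k,\theta,M)\,\eta\,\jt^{-\theta}.
\]
If the hypotheses also hold for some $k'>k$ with arbitrary finite constants, then $\|w\|_{H^{k'}}=O(\jt^{-\theta})$.
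\end{Lemma}

\begin{proof}
The Coriolis term is skew-adjoint, so the usual commutator estimates give
\[
\frac d{dt}\|w\|_{H^k}\le C_k\big(\|\na U\|_{W^{k,\infty}}+\|\na w\|_{L^\infty}\big)\|w\|_{H^k}+\|\cN_\nu(U)\|_{H^k}.
\]
While $\int\|\na w\|_{L^\infty}dt\le1$, Gronwall's lemma yields the stated bound. Since $\theta>1$, that bound improves the assumption when $\eta$ is small. The same inequality then gives the higher norms. If $t_0=-\infty$, the solutions with $w(-n)=0$ form a Cauchy sequence in $L^2$ by the energy estimate for their differences, and we pass to the limit.
\end{proof}

\section{Dispersive effect of the linearized flow}

Let $y\in L^1\cap L^\infty(-\infty,0)$ and $b=e^y$. We study the system
\begin{equation}\label{ODE}
\dot Y=\la\,a_\mu(b,\la)X,\qquad \dot X=-\la\, bY,\qquad a_\mu(b,\la)=\frac b{\mu^2\la^2+(1-\mu^2\la^2)b^3}.
\end{equation}
For $\mu=1$ it describes a wave of frequency $\la=|\xi_3|/|\xi|$ on a linear flow with absolute vorticity $b$. The parameter $\mu$ will record a change of time scale.

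\begin{Lemma}\label{lem:Jost}
Let $I\subset(0,\infty)$ be a compact interval, $0\le\mu\le1/\max I$ and $\|y\|_{L^1\cap L^\infty}\le M$. For $\la\in I$, \eqref{ODE} has a unique solution $Z=(Y,X)$ with $e^{-i\la t}Z\to(1,i)$ as $t\to-\infty$. It is bounded, and for $n\ge1$ and $\Theta\in C_c^\infty(I)$,
\begin{equation}\label{decay}
\Big|\int Z(t,\la)\Theta(\la)\,d\la\Big|\le C(n,I,M)\jt^{-n}\|\Theta\|_{C^n}.
\end{equation}
The difference of the solutions associated with $(y,\mu)$ and $(\tilde y,\tilde\mu)$ satisfies \eqref{decay} with the extra factor $\|y-\tilde y\|_{L^1}+|\mu-\tilde\mu|$.
\end{Lemma}

\begin{proof}
Write \eqref{ODE} as $\dot Z=\la(E+Q)Z$ with $E=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. On $I$ the denominator of $a_\mu$ is at least $\min(1,b^3)$. Hence there is $\delta>0$ such that $Q$ is holomorphic in $\la$, with $|Q|\le C|y(t)|$, near the rectangle $\Pi=I-i[0,\delta]$. The function $z=e^{-i\la t}Z$ must solve
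\begin{equation}\label{Volt}
z(t)=(1,i)+\int_{-\infty}^te^{\la(E-i)(t-s)}\la Q(s)z(s)\,ds.
\end{equation}
The matrix $\la(E-i)$ is normal with eigenvalues $0$ and $-2i\la$, so the exponential has norm at most $1$ when $\im\la\le0$. By iteration, $z$ is bounded and continuous on $\Pi$, holomorphic inside, and Lipschitz in $(y,\mu)\in L^1\times\R$. Thus $|Z|\le Ce^{-|t||\im\la|}$ on $\Pi$.

Fix $\la_0\in I$ and consider the $n$-fold primitive
\[
Z_n(\la)=\int_{\la_0-i\delta}^\la\frac{(\la-\zeta)^{n-1}}{(n-1)!}Z(t,\zeta)\,d\zeta .
\]
Integrating first horizontally and then vertically, we find for real $\la$ that
\[
|Z_n(\la)|\le Ce^{-\delta|t|}+C\int_0^\delta s^{n-1}e^{-s|t|}ds\le C\jt^{-n}.
\]
Now \eqref{decay} follows from $n$ integrations by parts. Differences are treated in the same way.
\end{proof}

For complex valued $\varphi\in C_c^\infty(I)$ we define
\[
\cF_{\mu,\varphi}(y)(t)=\re\int Y(t,\la)\varphi(\la)\,d\la .
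\]
By \eqref{ODE}, $\dot Y=\la a_\mu X$ and $\ddot Y=\la b\,\pa_ba_\mu\,\dot yX-\la^2a_\mu bY$. Lemma \ref{lem:Jost} therefore shows that $(\mu,y)\mapsto\cF_{\mu,\varphi}(y)$ is Lipschitz on bounded sets, from $\R\times\cX$ to $\cX$. It also shows that, with constants depending only on $\varphi$ and on the $L^1\cap L^\infty$ norms,
\begin{gather}
|\cF|+|\dot\cF|\le C\jt^{-2},\qquad |\ddot\cF|\le C\jt^{-2}(1+|\dot y(t)|),\label{Fbound}\\
\|\cF_{\mu,\varphi}(y)-\cF_{\tilde\mu,\varphi}(\tilde y)\|_{L^1\cap L^\infty}\le C\big(\|y-\tilde y\|_{L^1}+|\mu-\tilde\mu|\big).\label{FLip}
\end{gather}
Finally, a change of variables in \eqref{ODE} gives, for $\mu>0$,
\begin{equation}\label{scal}
\cF_{1,\varphi_\mu}\big(y(\mu\,\cdot)\big)(t)=\cF_{\mu,\varphi}(y)(\mu t),\qquad \varphi_\mu=\mu^{-1}\varphi(\cdot/\mu).
\end{equation}

In the rest of this section $\mu=1$. A \emph{wave integral} is a finite sum of functions
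\[
G(t,x)=\int e^{ix\cdot\xi}c(t,\xi)\,Z\big(t,|\xi_3|/|\xi|\big)\,d\xi ,
\]
where now $Z$ is one of $X,Y,\bar X,\bar Y$, and $c(t,\cdot)$ stays in a bounded subset of $C_c^\infty(\cO)$.

\begin{Lemma}\label{lem:disp}
Let $v(t,x)=\tilde v(t,B(t)x)$ be divergence free, where the components of $\tilde v$ are wave integrals and the matrices $B(t)^{\pm1}$ are bounded. Then for every $k$,
\begin{equation}\label{disp}
\|v(t)\|_{W^{k,\infty}}\le C\jt^{-7/5},\qquad \|v\cdot\na v(t)\|_{H^k}\le C\jt^{-12/5}.
\end{equation}
The constant depends only on $k$, on the bounds for $c$ and $B^{\pm1}$, and on a bound for $\|y\|_{L^1\cap L^\infty}$.
\end{Lemma}

\begin{proof}
Use spherical coordinates $(\rho,\vartheta,\alpha)$ for $\xi$ and write $G=\int Z(t,|\cos\vartheta|)\Theta(t,\vartheta,x)\,d\vartheta$. Since $|\pa_\vartheta^n\Theta|\le C\jx^n$, \eqref{decay} gives $|G|\le C_n\jx^n\jt^{-n}$.

Next we prove decay in $x$. If $|x_h|\le\delta|x|$ with $\delta$ small, then $|x\cdot\xi|\gtrsim|x|$ on the support of $c$, and integration by parts in $\rho$ gives $|G|\le C_n\jx^{-n}$. If $|x_h|\ge\delta|x|$ and $|x|\ge1$, stationary phase in $\alpha$, followed by two integrations by parts in $\rho$, gives
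\[
|\Theta|\le C|x|^{-1/2}\sum_\pm\big(1+\big|x_3\cos\vartheta\pm|x_h|\sin\vartheta\big|\big)^{-2}.
\]
The integral of the sum over $\vartheta$ is $O(|x|^{-1})$. Altogether
\begin{equation}\label{ptw}
|G|\le C_n\min\big(\jx^{-3/2},\jx^n\jt^{-n}\big).
\end{equation}
Spatial derivatives of wave integrals are wave integrals, so the first estimate follows by taking $n$ large.

The vector fields $\xi\cdot\na_\xi$ and $J\xi\cdot\na_\xi$ annihilate $|\xi_3|/|\xi|$. Hence $x\cdot\na G$ and $Jx\cdot\na G$ are wave integrals as well. In the region $|x_h|\ge\delta|x|$, $|x|\ge1$, the radial and azimuthal components of $\na G$ are therefore bounded by $C\jx^{-1}$ times wave integrals. Every term of a cross product $\na G_1\times\na G_2$ contains such a component. Using \eqref{ptw} there, and the rapid decay in $x$ elsewhere, we get
\[
|\na G_1\times\na G_2|\le C_n\min\big(\jx^{-5/2},\jx^n\jt^{-n}\big)\sum|G'|
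\]
for finitely many wave integrals $G'$. These are bounded in $L^2$ by Plancherel's theorem, so $\|\na G_1\times\na G_2\|_{L^2}\le C\jt^{-12/5}$.

Finally $v=\curl\Psi$, where $\Psi=\curl(-\Delta)^{-1}v$ has the same form as $v$, and $v\cdot\na v_j=\sum_l(\na v_j\times\na\Psi_l)_l$. A linear change of variables acts linearly on cross products of gradients. This proves the second estimate.
\end{proof}

\begin{Proposition}\label{prop:lin}
Let $y\in\cX$ satisfy $|y|=O(\jt^{-4})$, let $\varphi\in C_c^\infty((0,1))$, and put
\begin{equation}\label{A}
A(t)=\frac{b-1}2J+\dot y\,\Sigma,\qquad b=e^y .
\end{equation}
There is a real, symmetric, divergence free solution $v$ of
\begin{equation}\label{lin}
\pa_tv+Ax\cdot\na v+Av+Jv+\na q=0
\end{equation}
with the following properties.

{\rm(i)} $(\curl v)_3(t,0)=b\,\cF_{1,\varphi}(y)$ and $\pa_3v_3(t,0)=\frac d{dt}\cF_{1,\varphi}(y)$.

{\rm(ii)} \eqref{disp} holds with a constant depending only on $k$, $\varphi$ and a bound for $\|y\|_\cX$.

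{\rm(iii)} There are $\psi\in\cD$ and $R>0$ such that $\|v-\cW(t)\psi\|_{L^2}\to0$ as $t\to-\infty$ and, for all $k\ge0$,
\[
\|\jx\na^kv\|_{L^2}=O(\jt),\qquad \|\jx\na^kv\|_{L^2(|x|\ge R\jt)}=O(\jt^{-2}).
\]
\end{Proposition}

\begin{proof}
An axisymmetric field satisfies $Jx\cdot\na v=Jv$. So \eqref{lin} reads $Dv+\dot y\Sigma v+bJv+\na q=0$, with $D=\pa_t+\dot y\,\Sigma x\cdot\na$. Let $\omega=(\curl v)_3$. The third components of the curl and of the double curl of this equation are
\begin{equation}\label{scalar}
D(\omega/b)=\pa_3v_3,\qquad D\Delta v_3=-b\,\pa_3\omega .
\end{equation}
They are equivalent to it when the spectrum of $v$ avoids $\xi_h=0$.

Let $B=\diag(b^{1/2},b^{1/2},b^{-1})$, so that $De^{iB\xi\cdot x}=0$. Let $\la=|\xi_3|/|\xi|$ and $\mathcal Y=\re(\varphi(\la)Y(t,\la))$. Define $\beta(t,\xi)\in\mathbb C^3$ by
\[
B\xi\cdot\beta=0,\qquad (iB\xi\times\beta)_3=b\mathcal Y,\qquad i\xi_3\beta_3=b\dot{\mathcal Y}.
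\]
Since $|B\xi|^2=|\xi|^2/(b\,a_1(b,\la))$, system \eqref{ODE} says exactly that $\beta e^{iB\xi\cdot x}$ solves \eqref{scalar}. Fix a real radial $\chi\in C_c^\infty(\R^3\setminus\{0\})$ with integral $1$, and set
\[
v(t,x)=\tilde v(t,Bx),\qquad \tilde v(t,x)=\int e^{ix\cdot\xi}\beta(t,\xi)\chi(\xi)\,d\xi .
\]
This field is real and symmetric. Property (i) holds because $\la$ is uniformly distributed in $(0,1)$ on each sphere, and (ii) follows from Lemma \ref{lem:disp}.

For $y=0$ the same formula gives $\cW(t)\psi$ with some $\psi\in\cD$. Since $|y|=O(\jt^{-4})$, \eqref{Volt} shows that $z-(1,i)=O(\jt^{-3})$ and $\pa_\la z=O(\jt^{-2})$. By Plancherel's theorem,
\[
\|\jx\na^k(\tilde v-\cW(t)\psi)\|_{L^2}=O(\jt^{-2}).
\]
Moreover $\|\jx\na^k\cW(t)\psi\|_{L^2}=O(\jt)$, and $\cW(t)\psi$ decays rapidly for $|x|\ge R\jt$ by non-stationary phase. As $B=\mathrm{Id}+O(\jt^{-4})$, (iii) follows.
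\end{proof}

\section{Superposition of scattering solutions}

\begin{Def}
A \emph{scattering solution} is a solution $V\in C((-\infty,0];H^\infty)$ of $\cN_0(V)=0$ such that $\|V(t)-\cW(t)\phi\|_{L^2}\to0$ as $t\to-\infty$, for some $\phi\in\cD$.
\end{Def}

No smallness is assumed. We first show that such a solution is very quiet near the origin in the distant past. This will allow a much smaller, hence much slower, packet to travel through it.

\begin{Proposition}\label{prop:scat}
A scattering solution is symmetric, and there is $c>0$ such that for all $k\ge1$,
\begin{gather}
\|V-\cW(t)\phi\|_{H^k}+\|V\|_{W^{k,\infty}}+\|\pa_tV\|_{W^{k,\infty}}=O(\jt^{-3/2}),\label{glob}\\
\sup_{|x|\le c\jt}|\na^kV(t,x)|=O(\jt^{-4}).\label{loc}
\end{gather}
\end{Proposition}

\begin{proof}
It suffices to construct, for $t$ near $-\infty$, one solution satisfying \eqref{glob} and \eqref{loc}. Its gradient lies in $L^1_tL^\infty_x$, so the $L^2$ estimate shows that it is the only solution asymptotic to $\cW(t)\phi$. It is then symmetric and equal to $V$.

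\medskip\noindent{\bf Step 1.} The linear profile.

For $t\le-1$, let $S^a$ be the class of $g$ with $\|\pa_{t,x}^jg\|_{L^2}=O(|t|^{3/2-a-j})$ for all $j\ge0$. By Sobolev's inequality, $|\pa^j_{t,x}g|=O(|t|^{-a-j})$. Let $S_c^a$ be the subclass supported where $x/|t|$ lies in a suitable fixed compact subset of $\cO$. Use spherical coordinates $(\rho,\vartheta,\alpha)$ for $x$, and put $\Phi=t\sin\vartheta$. We say that a function has \emph{order $a$} if it is a finite sum $\sum e^{in\Phi}g_n$ with $g_0\in S^a$ and $g_n\in S_c^a$ for $n\ne0$. Derivatives preserve the order, orders add under products, and a function of order $a$ is $O(|t|^{3/2-a})$ in every $H^k$.

The Hessian of $\xi_3/|\xi|$ has determinant $\xi_3|\xi_h|^2/|\xi|^9$, which does not vanish on $\cO$. At a critical point of $x\cdot\xi\pm t\xi_3/|\xi|$ we have $x\cdot\xi=0$ and $|\xi_3|/|\xi|=\sin\vartheta$. Stationary phase, applied to a vector potential, gives
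\[
\cW(t)\phi=\re\curl(e^{i\Phi}\Psi)+r,\qquad \Psi\in S_c^{3/2},
\]
where $r$ is $O(|t|^{-\infty})$ in every $H^k$. We ignore $r$ below. The amplitude $g_1=i\na\Phi\times\Psi+\curl\Psi$ satisfies $\na\Phi\cdot g_1\in S_c^{5/2}$. Therefore $\cW\phi\cdot\na\cW\phi$ has order $4$.

\medskip\noindent{\bf Step 2.} Solving away an error.

Let $\mathcal L(u,P)=(\pa_tu+Ju+\na P,\dv u)$. Let $\mathcal R$ be a real $4$-vector of order $a\ge4$ whose last component has no $n=0$ term. We claim that there are $u$ of order $a-1$ and $P$ such that $\mathcal L(u,P)+\mathcal R$ has order $a+1$ and no $n=0$ term.

The mode $n=0$ is removed exactly by $u_0=-\int_0^\infty\cW(s)\PP\mathcal R_0(t-s)\,ds\in S^{a-1}$, where $\mathcal R_0$ is identified with its first three components. For $n\neq0$ we have $e^{-in\Phi}\mathcal Le^{in\Phi}=M_n+\mathcal L_1$, where
\[
M_n(u,P)=(in\pa_t\Phi\,u+Ju+inP\na\Phi,\ in\na\Phi\cdot u),\qquad \mathcal L_1(u,P)=(\pa_tu+\na P,\dv u).
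\]
The operator $\mathcal L_1$ maps $S_c^a$ to $S_c^{a+1}$, and the matrix $M_n$ is skew-Hermitian. Here $\pa_t\Phi=\sin\vartheta$ and $\na\Phi=t\rho^{-1}\cos\vartheta\,e_\vartheta$. The compression of $J$ to $e_\vartheta^\perp$ has eigenvalues $\pm i\sin\vartheta$. So $M_n$ is invertible for $|n|\ge2$, and we take the amplitude $-M_n^{-1}\mathcal R_n$.

The kernel of $M_1$ is spanned by $e=2^{-1/2}(e_\rho+ie_\alpha,\ \rho/t)$, and a direct computation gives
\[
\langle\mathcal L_1(\beta e),e\rangle=\Big(\pa_t+\frac xt\cdot\na+\frac3{2t}\Big)\beta .
\]
With $g=-\langle\mathcal R_1,e\rangle$, the function $\beta=|t|\int_1^\infty s^{3/2}g(st,sx)\,ds\in S_c^{a-1}$ makes $\mathcal L_1(\beta e)+\mathcal R_1$ orthogonal to $e$. Hence this vector equals $-M_1e'$ for some $e'\in S_c^a$, and we take the amplitude $\beta e+e'$. Negative $n$ are handled by conjugation. The claim follows.

\medskip\noindent{\bf Step 3.} Conclusion.

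Start from $\cW\phi$, whose error has order $4$, and add correctors by Step 2. A corrector of order $a-1$ creates nonlinear terms of order $a+\frac12$. After finitely many steps we obtain $U=\cW\phi+u'$, with $u'$ of order $3$, whose error and divergence have order $10$. The divergence is supported in $|x|\le C|t|$, so $U-\PP U$ and $\cN_0(\PP U)$ are $O(|t|^{-7})$ in every $H^k$.

Apply Lemma \ref{lem:stab} with $\theta=5$, translated to $(-\infty,T_0]$ with $-T_0$ large. It gives a solution equal to $U+O(|t|^{-5})$ in every $H^k$. This proves \eqref{glob}, the bound on $\pa_tV$ coming from the equation. For $|x|\le c|t|$ the oscillating terms vanish and only the mode $u'_0\in S^3$ remains, which proves \eqref{loc}.
\end{proof}

For a scattering solution let $b=1+(\curl V)_3(t,0)$. The vorticity equation at the origin reads $\dot b=b\,\pa_3V_3(t,0)$, and $b\to1$ as $t\to-\infty$. So $b>0$, and we may set
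\[
y_V=\log b\in\cX,\qquad N(V)=\sup_{t\le0}\jt^{5/4}\|\na V(t)\|_{L^\infty}.
\]
By symmetry, $\na V(t,0)$ is the matrix \eqref{A} with $y=y_V$. By \eqref{loc}, $|y_V|=O(\jt^{-4})$.

The constants in Proposition \ref{prop:scat} depend on $V$. The point of the next result is that its constants depend only on $\|y_V\|_\cX$ and $N(V)$, so that it can be iterated many times.

\begin{Proposition}\label{prop:step}
Let $\varphi\in C_c^\infty((0,1))$ and $M_0,M>0$. There are $C_0=C_0(\varphi,M_0)$, and $C_1,\kappa_0>0$ depending on $\varphi,M_0,M$, with the following property. If $V$ is a scattering solution with $\|y_V\|_\cX\le M_0$ and $N(V)\le M$, and if $0<\kappa\le\kappa_0$, then there is a scattering solution $V'$ such that
\[
\|y_{V'}-y_V-\kappa\cF_{1,\varphi}(y_V)\|_\cX\le C_1\kappa^2,\qquad N(V')\le N(V)+C_0\kappa+C_1\kappa^2 .
\]
\end{Proposition}

\begin{proof}
The dilate $V_\ell(t,x)=\ell^{-1}V(t,\ell x)$ is a scattering solution with the same $y_V$ and $N(V)$. Let $v$ be given by Proposition \ref{prop:lin} with $y=y_V$, and put $U=V_\ell+\kappa v$. With $B_\ell=V_\ell-A(t)x$ we have
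\[
\cN_0(U)=\PP\big(\kappa E_\ell+\kappa^2v\cdot\na v\big),\qquad E_\ell=B_\ell\cdot\na v+v\cdot\na B_\ell .
\]

Let $\ell\le\min(1,c/R)$. By \eqref{loc} and \eqref{glob}, the quantities $|B_\ell|/\jx$ and $|\na^jB_\ell|$, $j\ge1$, are $O(\jt^{-4})$ for $|x|\le R\jt$ and $O(\jt^{-3/2})$ everywhere, uniformly in $\ell$. Proposition \ref{prop:lin}(iii) then gives $\|E_\ell\|_{H^k}=O(\jt^{-3})$, uniformly in $\ell$. Also $B_\ell\to0$ locally uniformly with all spatial derivatives, so $E_\ell\to0$ in $H^k$ uniformly on compact time intervals. Hence $\sup_t\jt^{9/4}\|E_\ell\|_{H^k}\to0$ as $\ell\to0$. Furthermore $\|\na^jV_\ell\|_{L^\infty}=\ell^{j-1}\|\na^jV\|_{L^\infty}$.

From now on $C$ depends only on $\varphi,M_0,M$. Choosing $\ell$ small, depending on $V$ and $\kappa$, and using Proposition \ref{prop:lin}(ii), we obtain
\[
\|\na U\|_{W^{4,\infty}}\le C\jt^{-5/4},\qquad \|\cN_0(U)\|_{H^4}\le C\kappa^2\jt^{-9/4}.
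\]
For $\kappa\le\kappa_0$, Lemma \ref{lem:stab} yields a solution $V'=U+w\in C((-\infty,0];H^\infty)$ with
\[
\|w\|_{H^4}\le C\kappa^2\jt^{-5/4}.
\]
It is a scattering solution, with datum $\ell^{-1}\phi(\ell\,\cdot)+\kappa\psi$, and the bound on $N(V')$ follows.

We also need a time derivative of $w$. Write its equation as $\pa_tw+U\cdot\na w+g+\na q=0$, where $g=w\cdot\na(U+w)+Jw+\cN_0(U)$. Then $-\Delta q=\dv g+\sum\pa_iU_j\pa_jw_i$, so that $\|g\|_{H^3}+\|\na^2q\|_{H^2}\le C\kappa^2\jt^{-5/4}$. Since $U(t,0)=0$, we get $|\pa_t\na w(t,0)|\le C\kappa^2\jt^{-5/4}$. By Proposition \ref{prop:lin}(i), with $\cF=\cF_{1,\varphi}(y_V)$,
\[
e^{y_{V'}}=e^{y_V}(1+\kappa\cF)+(\curl w)_3(t,0),\qquad \dot y_{V'}=\dot y_V+\kappa\dot\cF+\pa_3w_3(t,0).
\]
These identities and the derivative of the second give the estimate in $\cX$.
\end{proof}

We are thus led to the following control system in $\cX$, in which $s$ measures progress from large to small scales:
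\begin{equation}\label{ctrl}
\pa_sy=\cF_{\mu,\varphi_s}(y),\qquad y|_{s=0}=0,\qquad 0\le s\le s_*.
\end{equation}
The control $s\mapsto\varphi_s\in C_c^\infty((0,1/\mu))$ is always piecewise constant. We call $y\in\cX$ \emph{reachable} if it is the endpoint of such a trajectory with $\mu=1$.

\begin{Proposition}\label{prop:real}
Every reachable $y$ is a limit in $\cX$ of functions $y_V$, with $V$ a scattering solution.
\end{Proposition}

\begin{proof}
Let $y(s)$ be the trajectory and $M_0=1+\max\|y(s)\|_\cX$. Let $C_0$ be the largest of the constants attached to the finitely many values of the control, and put $M=1+(C_0+1)s_*$. Take a partition of $[0,s_*]$ that contains the jumps of the control. Starting from $V=0$, apply Proposition \ref{prop:step} once for each interval, with $\kappa$ equal to its length. If the mesh is below $1/C_1$, the bound $N(V)\le M$ persists. The functions $y_V$ follow Euler's scheme for \eqref{ctrl} with local error $O(\kappa^2)$. By the discrete Gronwall lemma they stay within a constant times the mesh of $y(s)$. In particular the bound by $M_0$ persists too.
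\end{proof}

\section{Control of the strain}

For $\mu=0$, system \eqref{ODE} becomes the Sturm--Liouville equation
\[
HY=\la^2Y,\qquad H=-b^{-1}\pa_t\,b^2\pa_t ,
\]
and all frequencies $\la>0$ are available. Physically this is the regime of tall columns.

\begin{Lemma}\label{lem:dense}
For each $y\in\cX$, the space $\{\cF_{0,\varphi}(y):\varphi\in C_c^\infty((0,\infty))\}$ is dense in $\cX$.
\end{Lemma}

\begin{proof}
Let $\Lambda\in\cX^*$ annihilate this space, and extend $\Lambda$ complex linearly. We show that $\Lambda=0$.

When $\mu=0$, \eqref{Volt} defines $Y$ for all $\im\la\le0$, and $\la\mapsto Y(\cdot,\la)$ is holomorphic with values in $\cX$ for $\im\la<0$. The proof of \eqref{decay} applies uniformly to the translates $Z(t,\la+\zeta)$ for bounded $\zeta$ with $\re\zeta\ge0\ge\im\zeta$. So for $\varphi\in C_c^\infty((1,2))$ the function
\[
\zeta\mapsto\Lambda\Big(\int Y(\cdot,\la+\zeta)\varphi(\la)\,d\la\Big)
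\]
is holomorphic in that quadrant and continuous up to the positive real axis, where it vanishes. It therefore vanishes identically. As $\varphi$ is arbitrary,
\begin{equation}\label{ann}
\Lambda(Y(\cdot,\la))=0\qquad\text{whenever }\im\la<0 .
\end{equation}

Let $\mathcal C_R$ be the space of continuous functions on $(-\infty,0]$ that vanish for $t\le-R$. Let $\mathcal V:\mathcal C_R\to\mathcal C_R\cap C^2$ be the Volterra operator inverting $H$; it is an isomorphism. For $g\in\mathcal C_R\cap C^1$, the function $u_z=\sum_{n\ge0}z^n\mathcal V^{n+1}g$ solves $(H-z)u_z=g$. The function $h(z)=\Lambda(u_z)$ is entire, with $|h(z)|\le Ce^{C|z|^{1/2}}$.

Let $z=\pm ir$ with $r$ large, and consider on $H^1(e^{-2t}dt)$ the form
\[
\int_{-\infty}^0\big(b^2\dot u\,\pa_t(e^{-2t}\bar v)-z\,b\,u\,e^{-2t}\bar v\big)\,dt .
\]
After multiplication by $1\pm i$ it is coercive, uniformly in $r$. The Lax--Milgram theorem gives a solution of $(H-z)\tilde u=g$ that is bounded in $H^1(e^{-2t}dt)$. By the equation its norm in $H^3(e^{-2t}dt)$ is $O(r)$, and so $\|\tilde u\|_\cX=O(r)$. Choose $\la$ with $\la^2=z$ and $\im\la<0$. The Wronskian of $\tilde u-u_z$ and $Y(\cdot,\la)$ vanishes at $-\infty$, so the former is a multiple of the latter. By \eqref{ann}, $h(z)=\Lambda(\tilde u)=O(r)$.

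The Phragm\'en--Lindel\"of principle in the two half planes now shows that $h$ is affine. Its coefficient of $z^2$ gives $\Lambda(\mathcal V^3g)=0$. Since $\mathcal V$ has dense range in $\mathcal C_R$, the functions $\mathcal V^3g$ are dense in $\mathcal C_R\cap C^2$. The union of these spaces over $R$ is dense in $\cX$, so $\Lambda=0$.
\end{proof}

\begin{Lemma}\label{lem:ctrl}
For $\mu=0$, the endpoints of \eqref{ctrl} are dense in $\cX$.
\end{Lemma}

\begin{proof}
Let $\mathcal E$ be their closure. By continuous dependence, $\mathcal E$ is invariant under the local flow of each $\cF_{0,\varphi}$. Suppose that $m\notin\mathcal E$. Ekeland's principle \cite{Eke} gives $y\in\mathcal E$ such that
\[
\|y'-m\|\ge\|y-m\|-\tfrac12\|y'-y\|\qquad\text{for all }y'\in\mathcal E .
\]
Let $d=\|y-m\|>0$. By Lemma \ref{lem:dense} there is $\varphi$ with $\|\cF_{0,\varphi}(y)-(m-y)\|\le d/10$. Flowing from $y$ for a short time $s$ gives $y'\in\mathcal E$ with
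\[
\|y'-m\|\le d-\tfrac9{10}sd+o(s),\qquad \|y'-y\|\le\tfrac{11}{10}sd+o(s).
\]
This is a contradiction.
\end{proof}

Lemma \ref{lem:ctrl} only produces histories that are slow compared with the local rotation. A second application, on a still slower scale, removes that rotation.

\begin{Proposition}\label{prop:hist}
Let $\gamma\in C^\infty([-T,0])$ and $\delta>0$. For every sufficiently small $\mu>0$ there is a scattering solution $V$ such that $\tilde y(t)=y_V(t/\mu)$ satisfies
\[
\|\pa_t\tilde y-\gamma\|_{C^1([-T,0])}+\mu^{-1}\|e^{\tilde y}\|_{C^1([-T,0])}<\delta .
\]
\end{Proposition}

\begin{proof}
The condition is open in $\cX$. By Proposition \ref{prop:real} it is enough to satisfy it with a reachable function in place of $y_V$.

\medskip\noindent{\bf Step 1.} Prescribing the strain.

Choose $m\in\cX$ with $\dot m=\gamma$ on $[-T,0]$. By Lemma \ref{lem:ctrl}, some control steers \eqref{ctrl} with $\mu=0$ to within $\delta/10$ of $m$. By continuous dependence, the same control steers the system with small $\mu>0$ to within $\delta/5$ of $m$. By \eqref{scal}, there is a reachable $y_1$ with $\|y_1(\cdot/\mu)-m\|_\cX\le\delta/5$. We now fix $\mu$ and $y_1$.

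\medskip\noindent{\bf Step 2.} Removing the absolute vorticity.

Let $\Gamma>0$. By Lemma \ref{lem:ctrl} there is a trajectory $\zeta^0(s)$ of \eqref{ctrl} with $\mu=0$ and control $\varphi_s$, whose endpoint takes a value $-\Gamma'\le-\Gamma$ at $t=0$. For small $\sigma>0$ put $y_\sigma=y_1(\cdot/\sigma)$ and solve
\[
\pa_s\zeta=\cF_{\sigma,\varphi_s}(y_\sigma+\zeta),\qquad\zeta|_{s=0}=0 .
\]
The functions $y_\sigma$ are bounded in $L^\infty$, and $\|y_\sigma\|_{L^1}=O(\sigma)$. By \eqref{FLip} and Gronwall's lemma, $\|\zeta-\zeta^0\|_{L^1\cap L^\infty}=O(\sigma)$ as long as $\zeta$ exists. Then \eqref{Fbound} gives
\[
|\zeta|+|\pa_t\zeta|\le C\jt^{-2},\qquad|\pa_t^2\zeta|\le C\sigma^{-1}\jt^{-2}.
\]
So $\zeta$ exists in $\cX$ up to $s=s_*$. By \eqref{scal}, the function $y_2(t)=y_1(t)+\zeta(s_*,\sigma t)$ is reachable.

The first two derivatives of $y_2-y_1$ are $O(\sigma)$. Thus $y_2\to y_1-\Gamma'$ in $C^2([-T/\mu,0])$ as $\sigma\to0$. It remains to take $\Gamma$ large and then $\sigma$ small.
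\end{proof}

\section{Proof of Theorem \ref{thm:main} and Theorem \ref{thm:strain}}

\begin{proof}[Proof of Theorem \ref{thm:strain}]
Apply Proposition \ref{prop:hist} to $\gamma(\cdot+T)$, with $\delta=1/n$ and $\mu\le1/n$. Let $V$ be the resulting solution and $\phi$ its scattering datum. We first approximate $V$ by solutions with a small auxiliary viscosity $\nu$ on $[-1/\nu,0]$. Put
\[
z=V-\cW(t)\phi,\qquad g^\nu=e^{\nu t\Delta}\cW(t)\phi,\qquad U^\nu=g^\nu+z .
\]
The backward heat flow is harmless, because $\hat\phi$ has compact support and $\nu|t|\le1$. We have
\[
\cN_\nu(U^\nu)=-\nu\Delta z+\PP\big(U^\nu\cdot\na U^\nu-V\cdot\na V\big).
\]
Lemma \ref{lem:disp} with $y=0$ applies to $g^\nu$ and to $\cW\phi$, uniformly in $\nu$. Together with \eqref{glob} it gives, for every $j$,
\[
\|U^\nu\|_{W^{j,\infty}}\le C\jt^{-7/5},\qquad\|\cN_\nu(U^\nu)\|_{H^j}\le C\jt^{-12/5}.
\]
The last norm also tends to $0$ on compact time intervals. Hence $\sup\jt^{9/4}\|\cN_\nu(U^\nu)\|_{H^j}\to0$ as $\nu\to0$.

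By cutting off a vector potential, choose a symmetric, divergence free $u_0^\nu\in C_c^\infty$ within $\nu^2$ of $g^\nu(-1/\nu)$ in $H^{k+5}$. It differs from $U^\nu(-1/\nu)$ by $O(\nu^{3/2})$. Lemma \ref{lem:stab}, with $\theta=5/4$ and $\eta\to0$, shows that the solution $u^\nu$ of $\cN_\nu=0$ with $u^\nu(-1/\nu)=u_0^\nu$ exists up to time $0$. It also shows that $u^\nu\to V$ in $C([-T/\mu,0];H^{k+5})$, and so, by the equation, in $C^1([-T/\mu,0];H^{k+3})$.

Now $u(t,x)=\nu^{-1/2}u^\nu(t-1/\nu,\nu^{1/2}x)$ solves \eqref{NSC} with unit viscosity, $\Omega=1$ and $f=0$. The field $g^\nu(-1/\nu)=\cW(-1/\nu)e^{-\Delta}\phi$ has its spectrum in a fixed annulus. It is $O(1)$ in $L^2$, and $O(\nu^{3/2})$ in $L^\infty$ by stationary phase. Since $H^1\subset\dot B^{-1+3/p}_{p,1}$, scaling gives
\[
\|u(0)\|_{\dot B^{-1+\frac3p}_{p,1}}\le C\nu^{-1}\big(\nu^{\frac32(1-\frac2p)}+\nu^2\big)\le C\nu^{\frac12-\frac3p}.
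\]
This tends to $0$ because $p>6$.

Set $L_n=\mu^{-1/2}$ and $t_n=1/\nu-T/\mu$. Since $u^\nu(t,0)=0$, Taylor's formula and \eqref{A} show that, as $\nu\to0$, the rescaled absolute velocity converges in $C^1([0,T];C^k_{\rm loc})$ to
\[
\mu^{-1}\Big(\na V\Big(\frac{t-T}\mu,0\Big)+\frac12J\Big)x=\Big(\frac{e^{\tilde y(t-T)}}{2\mu}J+\pa_t\tilde y(t-T)\,\Sigma\Big)x .
\]
The last matrix is within $O(1/n)$ of $\gamma(t)\Sigma$ in $C^1([0,T])$. We conclude by choosing $\nu=\nu_n$ small enough.
\end{proof}

We now turn to the singularity. We shall use the change to the inertial frame. Let $R_t=e^{t\Omega J/2}$. Then $u$ solves \eqref{NSC} with force $f$ if and only if
\begin{equation}\label{frame}
R_tu(t,R_t^{-1}x)+\frac\Omega2Jx
\end{equation}
solves the non-rotating equations with force $R_tf(t,R_t^{-1}x)$. In particular the axisymmetric fields $\bar u_n$ of Theorem \ref{thm:strain} solve the unforced, non-rotating Navier--Stokes equations.

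\begin{proof}[Proof of Theorem \ref{thm:main}]
Rescaling $t$ and $x$, and reflecting $x_1$ if $\Omega<0$, changes the norms only by constants. So we may assume that $\nu=\Omega=1$. By embedding we may assume that $6<p\le9$. Let $\delta>0$ be small. Fix $t_*\in(\frac12,1)$ with
\[
\int_{t_*}^{2-t_*}\|F_*\|_{L^3}\,dt\le\delta,
\]
and let $W=U_*(t_*)$.

\medskip\noindent{\bf Step 1.} Stretching amplifies a small field into $W$.

Choose a real, divergence free $\tilde W$, with Fourier transform in $C_c^\infty(\{\xi_3\ne0\})$, such that $\|\tilde W-W\|_{L^3}<\delta$. The Schwartz field $h=\tilde W-\na\pa_3^{-1}\tilde W_3$ is horizontal, and $\PP h=\tilde W$. Put
\[
h_\sigma(x)=\sigma^{-1}h(\sigma^{-1}x_h,\sigma^2x_3),\qquad\text{so that}\quad\|h_\sigma\|_{L^3}=\sigma^{-1}\|h\|_{L^3}.
\]
Fix $\sigma_0$ so large that $\|\PP h_{\sigma_0}\|_{L^3}<\delta$. Let $\sigma(s)>0$ be smooth, equal to $\sigma_0$ for $s\le1$ and to $1$ for $s\ge2$, and let $\Gamma=-2\sigma'/\sigma$.

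The operator $\mathcal T=\pa_s+\Gamma(s)(\Sigma x\cdot\na+\Sigma)$ annihilates $h_{\sigma(s)}$ and maps gradients to gradients. Hence $z=\PP h_{\sigma(s)}$ solves $\mathcal Tz+\na q=0$, where $q$ is a Schwartz function that vanishes for $s\notin[1,2]$. Cut off $q$ and a Schwartz vector potential of $z$ at a large radius, keeping the same names. We obtain smooth $z,q$ with compact support in $x$ and $\dv z=0$, such that $\pa_sz=0$ and $q=0$ for $s\notin[1,2]$, and
\begin{equation}\label{amp}
\|z(0)\|_{L^3}+\int_1^2\|\mathcal Tz+\na q\|_{L^3}\,ds+\|z(3)-W\|_{L^3}\le3\delta .
\end{equation}

\medskip\noindent{\bf Step 2.} Blow-up in a pure strain.

For small $\tau>0$ put
\[
\gamma(t)=\tau^{-1}\Gamma(t/\tau),\qquad T_*=3\tau+1-t_*,\qquad T=T_*+1-t_* .
\]
Let $\tilde U,\tilde P,\tilde F$ be $U_*,P_*,F_*$ evaluated at time $t+t_*-3\tau$. Let $\theta$ be smooth and nondecreasing, equal to $0$ for $s\le\frac14$ and to $1$ for $s\ge\frac34$. Set $\theta_1=\theta(t/\tau)$ and $\theta_2=\theta(t/\tau-2)$. On $[0,T_*)$ define
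\begin{gather*}
w=\theta_1(1-\theta_2)z(t/\tau)+\theta_2\tilde U,\qquad\pi=\tau^{-1}q(t/\tau)+\theta_2\tilde P,\\
g=\pa_tw-\Delta w+w\cdot\na w+\gamma(\Sigma x\cdot\na w+\Sigma w)+\na\pi .
\end{gather*}
For $t\ge3\tau$ we have $g=\tilde F$, and we use this formula to extend $g$ to $[0,T]$. On $[0,3\tau]$, the terms of size $\tau^{-1}$ contribute to $\|g\|_{L^1L^3}$ at most the three terms of \eqref{amp}, up to $O(\tau)$. All other terms contribute $O(\tau)$. We fix $\tau$ so small that $\|g\|_{L^1(0,T;L^3)}\le5\delta$.

\medskip\noindent{\bf Step 3.} Replacing the pure strain by an actual flow.

Apply Theorem \ref{thm:strain} with this $\gamma$ and $T$, and with $k+3$ in place of $k$. Let $\bar P_n$ be the pressure of $\bar u_n$, normalized by $\bar P_n(t,0)=0$. The field $\Psi_n=\int_0^1s\,\bar u_n(t,sx)\times x\,ds$ satisfies $\curl\Psi_n=\bar u_n$. Take $\chi\in C_c^\infty(\R^3)$ equal to $1$ near $K$. On $[0,T_*)$ define
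\begin{gather*}
v_n=\bar u_n+w-\theta_2\curl(\chi\Psi_n),\qquad P_n=\bar P_n+\pi-\theta_2\chi\bar P_n,\\
g_n=\pa_tv_n-\Delta v_n+v_n\cdot\na v_n+\na P_n .
\end{gather*}
The force $g_n$ is supported in a fixed ball and vanishes for $t$ near $0$.

For $t\ge3\tau$ we have $v_n=\tilde U+Z_n$, where $Z_n=\curl((1-\chi)\Psi_n)$ vanishes near $K$. The two fields do not interact, and so
\[
g_n=\tilde F+\pa_tZ_n-\Delta Z_n+Z_n\cdot\na Z_n+\na((1-\chi)\bar P_n).
\]
This formula extends $g_n$ smoothly to $[0,T]$, across the singular time. On $[2\tau,T]$ we have $\gamma=0$. There $\bar u_n$ and $\Psi_n$ tend to $0$ in $C^1_tC^{k+3}_{\rm loc}$, and by the equation $\bar P_n\to0$ in $C_tC^{k+1}_{\rm loc}$. On $[0,2\tau]$ we have $\theta_2=0$ and $\bar u_n\to\gamma\Sigma x$. It follows that
\[
g_n\to g\quad\text{in }C([0,T];C^k).
\]
We multiply $g_n$ by a fixed cut-off in time, with values in $[0,1]$, equal to $1$ on $[0,T_*]$ and to $0$ near $T$.

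\medskip\noindent{\bf Step 4.} Return to the rotating frame.

Write $L=L_n$ and $R_t=e^{tL^2J/2}$. Let $u=u_n$ on $[0,t_n]$, and afterwards
\begin{align*}
u(t_n+L^2t,Lx)&=L^{-1}\Big(R_t^{-1}v_n(t,R_tx)-\frac{L^2}2Jx\Big),&&0\le t<T_*,\\
f(t_n+L^2t,Lx)&=L^{-3}R_t^{-1}g_n(t,R_tx),&&0\le t\le T,
\end{align*}
with $f=0$ at all other times. Since $\bar u_n$ is axisymmetric, $u-u_n$ is smooth, has compact support in $x$, and vanishes for times near $t_n$. By \eqref{frame}, $u$ is the strong solution of \eqref{NSC} with datum $u_0=u_n(0)$ and force $f\in C_c^\infty$. As $v_n=\tilde U$ on $K$ for $t\ge3\tau$, the norm $\|u\|_{L^\infty}$ is unbounded as $t\uparrow t_n+L^2T_*$. This proves (i).

For large $n$, scaling gives
\[
\|f\|_{L^1L^3}\le6\delta,\qquad\|\na f\|_{L^1W^{k-1,3}}=O(L_n^{-1}),\qquad\|f\|_{L^\infty W^{k,3}}=O(L_n^{-2}),
\]
while $u_n(0)\to0$ in $\dot B^{-1+3/p}_{p,1}$. The required smallness follows by taking $\delta$ small and then $n$ large.

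\medskip\noindent{\bf Step 5.} The non-rotating flow is global.

This is the classical argument. Let $2/r+3/p=1$, so that $r\ge3$ because $p\le9$. Then $\|e^{t\Delta}a\|_{L^r(\R^+;L^p)}\simeq\|a\|_{\dot B^{-1+3/p}_{p,r}}$, and this space contains both $L^3$ and $\dot B^{-1+3/p}_{p,1}$. By Minkowski's inequality, the solution of the Stokes system with data $(u_0,f)$ is $O(\varepsilon)$ in $L^rL^p$. The Navier--Stokes bilinear operator is bounded on $L^rL^p$ \cite{FJR}. We may assume that $\varepsilon$ is small, and a continuity argument then bounds the strong solution with $\Omega=0$ in $L^rL^p$ on its maximal interval. By the Prodi--Serrin criterion it is global. This proves (ii).
\end{proof}

\end{document}
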